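\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,top=1in,right=1in,bottom=1in]{geometry}
\usepackage{titlesec}
\titleformat{\subsection}[hang]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\def\ex{{\rm ex}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\FF{{\mathcal F}}
\def\Hh{{\mathcal H}}
\def\JJ{{\mathcal J}}
\def\PP{{\mathcal P}}
\def\Ss{{\mathcal S}}
\def\TT{{\mathcal T}}

\begin{document}

\pagestyle{myheadings}
\markright{{\small{\sc Exponents of hypergraph trees}}}

\title{\vspace{-0.5in} Tur\'an exponents of hypergraph trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-0.6in}

\begin{abstract}
An $r$-uniform hypergraph is an {\em $r$-tree} if its edges can be listed so that each edge meets the union of the earlier ones inside a single earlier edge. We determine which orders of magnitude the Tur\'an number of such a tree can have.

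For a rational $\alpha$, there are an integer $r$ and an $r$-tree $\TT$ with $\ex_r(n,\TT)=\Theta(n^{r-\alpha})$ if and only if $\alpha=1$ or $\alpha\geq 2$. The main step is a universality theorem. Every extremal problem on codes with a prescribed intersection structure, and hence every problem on $(n,k,L)$-systems, has the same order of magnitude as the Tur\'an problem for one tree of radius two, apart from an integer power of $n$. We also characterize the trees whose Tur\'an numbers have order $n^{r-1}$ or $n^{r-2}$, and show that no algorithm finds the exponent of a given tree.
\end{abstract}

\section{Introduction}
\subsection{Basic definitions and earlier results}

By an {\em $r$-graph} we mean a finite family of $r$-element sets, called its edges; throughout, $r\geq 2$. We write $[n]=\{1,\dots,n\}$. The {\em Tur\'an number} $\ex_r(n,\FF)$ is the largest size of an $n$-vertex $r$-graph with no copy of $\FF$, and the same notation is used when a finite collection of $r$-graphs is forbidden. In all asymptotic statements $n\to\infty$ and everything else is fixed.

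An {\em $r$-tree} is an $r$-graph with at least two edges $E_1,E_2,\dots$, in which every $E_i$ with $i>1$ has a {\em parent} $E_{p(i)}$, where $p(i)<i$, such that
\[ E_i\cap (E_1\cup\dots\cup E_{i-1})\subseteq E_{p(i)}. \]
We regard the order and the parents as fixed. A tree has {\em radius two} if every edge other than $E_1$ is a child or a grandchild of $E_1$. Matchings, sunflowers, loose paths, tight paths and $(a,b)$-blowups of graph trees are all $r$-trees.

The aim of this paper is to describe all possible orders of magnitude of $\ex_r(n,\TT)$ for $r$-trees $\TT$. Greedy embedding gives $\ex_r(n,\TT)=O(n^{r-1})$, and most earlier work concerns the coefficient of $n^{r-1}$. For tight trees this is Kalai's conjecture, whose proof appeared recently in~\cite{MV}. A general result in another direction involves $\sigma(\TT)$, the least size of a set that meets each edge of $\TT$ in exactly one vertex.

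\begin{theorem}[F\"uredi and Jiang~\cite{FJ}]\label{th:FJ}
Let $r\geq 4$, and let $\TT$ be an $r$-tree each edge of which has at least two vertices of degree one. Then
\[ \ex_r(n,\TT)=(\sigma(\TT)-1)\binom{n}{r-1}+O(n^{r-2}). \]
\end{theorem}

The same leading term was obtained for many blowups of trees by F\"uredi, Jiang, Kostochka, Mubayi and Verstra\"ete~\cite{FJKMV}, and for bushes by F\"uredi and Kostochka~\cite{FK}. When all edges have a common vertex this term vanishes, and even the order of magnitude is in question. The basic case is the following.

\begin{theorem}[Frankl and F\"uredi~\cite{FF85}]\label{th:FF}
If $\TT$ consists of two $r$-sets with $\ell$ common vertices, then
$\ex_r(n,\TT)=\Theta\left(n^{\max\{\ell,\,r-\ell-1\}}\right)$.
\end{theorem}

Sunflowers with more petals have the same order, see~\cite{FF87,BBS}. As far as we know, the exponent is an integer for every tree for which it has been determined. The counting step of the $\Delta$-system method, as it is used in~\cite{FK}, also produces only integer powers of $n$.

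Fractional exponents are known when several trees are forbidden together. An {\em $(n,k,L)$-system} is a $k$-graph on $n$ vertices in which the size of the intersection of any two edges lies in $L$; so it is defined by forbidding a collection of two-edge trees. Frankl~\cite{Frankl} showed that every rational number $\geq 1$ is the exponent of the maximum size of such systems for some $k$ and $L$. Kupavskii and Terekhov~\cite{KT} recently described these exponents in terms of entropy. For forbidden hypergraphs that need not be trees, rational exponents were realized by Fitch~\cite{Fitch} with finite collections, and by Liu and Dai~\cite{LD}, in the range $[r-1,r]$, with a single $r$-graph.

\subsection{New results, trees and codes}

We begin with the complete list of rational exponents of single trees.

\begin{theorem}\label{th:rat}
Let $\alpha$ be rational. There are an integer $r$ and an $r$-tree $\TT$ with
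\[ \ex_r(n,\TT)=\Theta(n^{r-\alpha}) \]
if and only if $\alpha=1$ or $\alpha\geq 2$.
\end{theorem}

To state the general result we need codes. A {\em difference structure} on $[k]$ is a family $\DD$ of subsets of $[k]$ that contains $\emptyset$ and is closed under unions. It is {\em proper} if $\DD\neq 2^{[k]}$. A set $\CC\subseteq[n]^k$ is a {\em $\DD$-code} if $\{i: x_i\neq y_i\}\in\DD$ for all $x,y\in\CC$. Let $M(n,\DD)$ be the largest size of a $\DD$-code in $[n]^k$, and let
\[ d(n,\DD)=M(n,\DD)/n^k \]
be its density. The complements of the members of $\DD$ form an intersection structure in the sense of the $\Delta$-system method, and $\DD$-codes are the $\mathcal M$-systems of~\cite{KT}. Our main theorem is this.

\begin{theorem}\label{th:main}
Let $\PP_1,\dots,\PP_w$ be proper difference structures, each on at most $h$ points. For every $r\geq r_0(h)$ there is an $r$-tree $\TT$ of radius two such that
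\begin{equation}\label{eq:main}
\ex_r(n,\TT)=\Theta\Big(n^r\max_{1\leq i\leq w} d(n,\PP_i)\Big).
\end{equation}
Conversely, every $r$-tree $\TT$ satisfies~\eqref{eq:main} for some proper difference structures $\PP_1,\dots,\PP_w$ on $[r]$.
\end{theorem}

The converse part is a standard use of $\Delta$-systems, and it holds for finite collections of trees as well (Lemma~\ref{reduce}). The new part is the construction of $\TT$. Together they show that one tree can do the work of any finite collection.

\begin{corollary}\label{cor:fam}
For every finite nonempty collection $\mathfrak F$ of $k$-trees and every $r\geq r_0(k)$ there is an $r$-tree $\TT$ with $\ex_r(n,\TT)=\Theta\big(n^{r-k}\ex_k(n,\mathfrak F)\big)$. In particular, for every $L\subsetneq\{0,\dots,k-1\}$ there is an $r$-tree whose Tur\'an number has the order of $n^{r-k}$ times the maximum size of an $(n,k,L)$-system.
\end{corollary}

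By~\eqref{eq:main} and Remark 1 below, every $r$-tree has a number $\alpha(\TT)$ with $\ex_r(n,\TT)=n^{r-\alpha(\TT)+o(1)}$. These numbers have a meaning in information theory. For proper $\DD$, the limit of $-\log_n d(n,\DD)$ is the broadcast rate of an index coding problem, and every positive broadcast rate arises in this way; compare~\cite{AHLSW}. Thus the numbers $\alpha(\TT)$ are exactly the positive broadcast rates. We do not use this interpretation in the proofs.

The two largest orders of magnitude can be recognized by a finite test. Given a difference structure $\DD$ on $[r]$, a {\em $\DD$-coloring} of an $r$-tree $\TT$ is a map $\chi:V(\TT)\to[r]$ that is bijective on each edge and satisfies
\[ \chi(E_{p(i)}\setminus E_i)\in\DD\quad\mbox{for all } i>1. \]
Note that $\chi(E_{p(i)}\setminus E_i)=\chi(E_i\setminus E_{p(i)})$. For disjoint nonempty sets $P_1,\dots,P_c\subseteq[r]$, let $\Ss(P_1,\dots,P_c)$ consist of those $D\subseteq[r]$ that either meet at least three of the $P_j$ or meet none of them in exactly one point. This is a proper difference structure.

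\begin{theorem}\label{th:top}
Let $\TT$ be an $r$-tree.

{\rm (i)} If $\TT$ has no $\Ss(P)$-coloring for some nonempty $P\subseteq [r]$, then $\ex_r(n,\TT)=\Theta(n^{r-1})$.

{\rm (ii)} If {\rm (i)} does not apply, but $\TT$ has no $\Ss(P_1,\dots,P_c)$-coloring for some $P_1,\dots,P_c$, then $\ex_r(n,\TT)=\Theta(n^{r-2})$.

{\rm (iii)} In all other cases, $\ex_r(n,\TT)=O\big(n^{r-2-1/(r-1)}\big)$.
\end{theorem}

For example, an $\Ss(\{1\})$-coloring exists exactly when the edges have a common vertex, and an $\Ss([r])$-coloring exists exactly when no edge shares $r-1$ vertices with its parent. No finite test covers all exponents.

\begin{theorem}\label{th:undec}
No algorithm decides, given $r$, an $r$-tree $\TT$ and an integer $a$, whether $\ex_r(n,\TT)=n^{a+o(1)}$.
\end{theorem}

The corresponding fact for codes was derived in~\cite{KT} from a theorem of Yashfe~\cite{Yashfe}; Theorem~\ref{th:main} carries it over to trees. Our bound on $r_0(h)$ comes from Ramsey's theorem and is very large. We do not know the least uniformity of a tree with a fractional exponent, and our results say nothing about leading coefficients.

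The paper is organized as follows. Section~\ref{s:delta} recalls F\"uredi's lemma and reduces trees to codes. Section~\ref{s:claims} finds a common form for the difference structures that our tree has to accommodate, and Section~\ref{s:main} uses it to prove Theorem~\ref{th:main}. Theorem~\ref{th:top} is proved in Section~\ref{s:top}, and Theorems~\ref{th:rat} and~\ref{th:undec} in Section~\ref{s:rat}.

\section{The $\Delta$-system method and a reduction to codes}\label{s:delta}

Distinct sets $F_1,\dots,F_q$ form a {\em $q$-star with kernel $A$} if any two of them intersect exactly in $A$. Given a partition $(X_1,\dots,X_r)$ of $[n]$, the {\em pattern} of a set $S\subseteq[n]$ is $\{i: S\cap X_i\neq\emptyset\}$.

\begin{lemma}[F\"uredi~\cite{Furedi}]\label{delta}
For all $r$ and $q$ there is a $c(r,q)>0$ with the following property. Every $r$-graph $\Hh$ on $[n]$ has a subgraph $\Hh^*$ with $|\Hh^*|\geq c(r,q)|\Hh|$ for which there are a partition $(X_1,\dots,X_r)$ of $[n]$ and an intersection-closed family $\JJ$ of proper subsets of $[r]$ such that

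1. each edge of $\Hh^*$ has one vertex in each $X_i$;

2. for each $F\in\Hh^*$, the patterns of the sets $F\cap F'$ with $F'\in\Hh^*\setminus\{F\}$ are precisely the members of $\JJ$;

3. each such set $F\cap F'$ is the kernel of a $q$-star in $\Hh^*$.
\end{lemma}

{\bf Remark 1.} {\em Let $\DD$ be a difference structure on $[k]$. Cutting the alphabet into pieces of size at most $n$ shows that
\begin{equation}\label{eq:scale}
M(n,\DD)\leq M(n',\DD)\leq\lceil n'/n\rceil^k M(n,\DD)\quad\mbox{for } n\leq n'.
\end{equation}
The coordinatewise product of two $\DD$-codes is a $\DD$-code, so $M(nn',\DD)\geq M(n,\DD)M(n',\DD)$. Hence $\lim_{n\to\infty}\log_n M(n,\DD)$ exists, see~\cite{RT,KT}.}

\medskip
We identify a word $x\in[n]^r$ with the $r$-set $\{(i,x_i): i\in[r]\}$. A code thus becomes an $r$-partite $r$-graph on $rn$ vertices. The next lemma is the usual embedding argument of the method, as in~\cite{FF87}; for $(n,k,L)$-systems it is due to F\"uredi~\cite{Furedi}.

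\begin{lemma}\label{reduce}
Let $\mathfrak F$ be a finite nonempty collection of $r$-trees. Then
\[ \ex_r(n,\mathfrak F)=\Theta\big(\max\nolimits_{\DD} M(n,\DD)\big), \]
where $\DD$ runs over the difference structures on $[r]$ for which no member of $\mathfrak F$ has a $\DD$-coloring. All these structures are proper, and $\{\emptyset\}$ is one of them.
\end{lemma}

\begin{proof}
Coloring edge by edge shows that every $r$-tree has a $2^{[r]}$-coloring. No $r$-tree has a $\{\emptyset\}$-coloring, since it has at least two edges.

If a $\DD$-code contains a copy of a tree, then coloring each vertex $(i,x_i)$ with $i$ gives a $\DD$-coloring of the tree. So $\ex_r(n,\mathfrak F)\geq M(\lfloor n/r\rfloor,\DD)$ for each $\DD$ in the maximum, and the lower bound follows from~\eqref{eq:scale}.

For the upper bound, let $\Hh$ be a nonempty $n$-vertex $r$-graph containing no member of $\mathfrak F$. Apply Lemma~\ref{delta} with $q$ equal to the largest number of vertices of a tree in $\mathfrak F$, and put $\DD=\{\emptyset\}\cup\{[r]\setminus A: A\in\JJ\}$. This is a difference structure, and $|\Hh^*|\leq M(n,\DD)$ by properties 1 and 2. It remains to show that no $\TT\in\mathfrak F$ has a $\DD$-coloring.

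Suppose that $\chi$ is one. We embed $\TT$ in $\Hh^*$ edge by edge, sending each vertex $v$ into $X_{\chi(v)}$. The image of $E_1$ is arbitrary. When we reach $E_i$, the image of $E_i\cap E_{p(i)}$ is a subset of an edge of $\Hh^*$, and its pattern is in $\JJ$. By properties 2 and 3 it is the kernel of a $q$-star in $\Hh^*$. Fewer than $q$ vertices have been used, so some edge of this star has no used vertex outside the kernel. We map $E_i$ onto that edge. This embeds $\TT$ in $\Hh$, a contradiction.
\end{proof}

Lemma~\ref{reduce} gives the converse part of Theorem~\ref{th:main}. It also shows that Corollary~\ref{cor:fam} follows from the direct part.

\section{General claims on difference structures}\label{s:claims}

In this section $\DD$ is a difference structure on $[r]$ such that
\begin{equation}\label{eq:dense}
\mbox{\em every $h$-element subset of $[r]$ contains a nonempty member of $\DD$.}
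\end{equation}
Call a member of $\DD$ {\em short} if it has at most $h$ elements. An {\em $\ell$-fan at $e$} is a sequence of $\ell+1$ short members $D_0,\dots,D_\ell$, all containing $e$, such that the sets $D_i\setminus\{e\}$ are pairwise disjoint. If $\{e\}\in\DD$, then $\ell+1$ copies of $\{e\}$ form an $\ell$-fan. Note that any set of at most $\ell$ points other than $e$ is disjoint from some member of an $\ell$-fan at $e$.

\begin{lemma}\label{fans}
For every $\ell$ there is a set $S(\ell)\subseteq[r]$ with $|S(\ell)|\leq h^2(\ell+1)$ such that at each $e\notin S(\ell)$ there is an $\ell$-fan whose members are disjoint from $S(\ell)$.
\end{lemma}

\begin{proof}
Start with $S_0=\emptyset$. Suppose that at some point $e_i\notin S_{i-1}$ there is no $\ell$-fan disjoint from $S_{i-1}$. In particular, $\{e_i\}\notin\DD$. Take a maximal collection of short members that contain $e_i$, avoid $S_{i-1}$, and are pairwise disjoint apart from $e_i$. It has at most $\ell$ members. Obtain $S_i$ by adding these members and the point $e_i$ to $S_{i-1}$. By maximality,
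\begin{equation}\label{eq:block}
\mbox{\em every short member containing $e_i$ meets $S_i\setminus\{e_i\}$.}
\end{equation}

Suppose that this process lasts $h$ steps. By~\eqref{eq:dense}, the set $\{e_1,\dots,e_h\}$ contains a nonempty member $D$ of $\DD$. Let $i$ be the least index with $e_i\in D$. The other points of $D$ were chosen outside $S_i$, contrary to~\eqref{eq:block}. So the process stops after fewer than $h$ steps, each of which adds at most $h(\ell+1)$ points.
\end{proof}

\begin{lemma}\label{homog}
For all $h$ and $z$, every sufficiently large subset of $[r]$ contains a $z$-element set all of whose subsets with at least $h$ elements belong to $\DD$. The size required depends only on $h$ and $z$.
\end{lemma}

\begin{proof}
Using~\eqref{eq:dense}, color each $h$-set $\{a_1<\dots<a_h\}$ with a nonempty $I\subseteq[h]$ such that $\{a_i: i\in I\}\in\DD$. Ramsey's theorem gives points $b_1<\dots<b_{h(z+1)}$ all of whose $h$-subsets have the same color $I$. Let $Z=\{b_h,b_{2h},\dots,b_{zh}\}$. Any $|I|$ points of $Z$ can be completed by other points $b_j$ to an $h$-set in which they occupy the positions in $I$. So every $|I|$-subset of $Z$ is in $\DD$, and larger subsets are unions of these.
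\end{proof}

In the next lemma it is important that the size $t$ depends neither on $\DD$ nor on $z$.

\begin{lemma}\label{form}
Let $h,g,z$ be positive integers, let $t=h^2(g+1)+h$, and let $r$ be large enough in terms of $h,g,z$. Then there are disjoint sets $K,B,Z\subseteq[r]$ with $|K|=h$, $|B|=t$ and $|Z|=z$ such that

{\rm (a)} $B$ is a union of short members of $\DD$;

{\rm (b)} every subset of $Z$ with at least $h$ elements belongs to $\DD$;

{\rm (c)} $[r]\setminus(K\cup B\cup Y)\in\DD$ for every $Y\subseteq[r]$ with $|Y|\leq g$.
\end{lemma}

\begin{proof}
Let $S=S(g)$ and $S'=S(h+t+g)$ be given by Lemma~\ref{fans}. For each $e\in S'\setminus S$, fix a $g$-fan at $e$ that is disjoint from $S$. The union of $S$, $S'$ and the members of these fans has size bounded in terms of $h$ and $g$. By Lemma~\ref{homog}, outside this union there is a set $Z^*$ of size $h+t+z$ all of whose subsets with at least $h$ elements are in $\DD$.

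Let $B_0$ be the union of the short members contained in $S$. By~\eqref{eq:dense}, $|S\setminus B_0|<h$. Using disjoint subsets of $Z^*$, enlarge $B_0$ to a $t$-set $B$ and enlarge $S\setminus B_0$ to an $h$-set $K$. Let $Z$ consist of $z$ of the remaining points of $Z^*$. Then (b) holds. Since $|S|\leq t-h$, the set $B\setminus B_0$ has at least $h$ points. It is the union of its $h$-subsets, and these are short members. This gives (a).

For (c), it is enough to find, for each $e\notin K\cup B\cup Y$, a member of $\DD$ that contains $e$ and avoids $K\cup B\cup Y$. If $e\notin S'$, then there is an $(h+t+g)$-fan at $e$, and one of its members works. Otherwise $e\in S'\setminus S$. The fan fixed at $e$ avoids $S\cup Z^*$, which contains $K\cup B$, and one of its members also avoids $Y$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

We need a tree that is absent from certain codes built from the $\PP_i$, but is present in every much larger hypergraph. The first edge of the tree will have one block of vertices for each type of difference structure that has to be accommodated. The danger is that a copy of the tree in one of our codes spreads the relevant coordinates over many blocks. The second level of the tree is designed to prevent this.

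\subsection{Basic construction}\label{ss:constr}

Let $\PP_i$ have $k_i\leq h$ points. We may assume that
\begin{equation}\label{eq:nosingle}
\mbox{\em no $\PP_i$ has a one-element member.}
\end{equation}
Indeed, suppose that $\{v\}\in\PP$, and let $\PP'=\{P\in\PP: v\notin P\}$, regarded as a structure on the other points. Fixing the coordinate $v$ gives $M(n,\PP)\leq nM(n,\PP')$, and adding an unrestricted coordinate gives the reverse inequality. So $d(n,\PP)=d(n,\PP')$. Also, $\PP'$ is proper if $\PP$ is, so repeating this step leaves at least one point.

Call a difference structure $\DD$ on $[r]$ {\em rich} if for every $i$ and every injection $\pi:[k_i]\to[r]$ there is a set $P\subseteq[k_i]$ with
\[ P\notin\PP_i\quad\mbox{and}\quad\pi(P)\in\DD. \]
For example, $2^{[r]}$ is rich. Since $\emptyset\in\PP_i$, every rich structure satisfies~\eqref{eq:dense}. Put
\[ N=2h^2,\qquad g=hN,\qquad t=h^2(g+1)+h,\qquad z=2^{2^t}t+g+h, \]
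and let $r$ be large enough for Lemma~\ref{form}. For each rich $\DD$, fix sets $K_\DD,B_\DD,Z_\DD$ as in that lemma. If $B_\DD=\{b_1<\dots<b_t\}$, then the {\em type} of $\DD$ is the family $\{I\subseteq[t]:\{b_a: a\in I\}\in\DD\}$. Let $\tau_1,\dots,\tau_m$ be the distinct types of rich structures, so $1\leq m\leq 2^{2^t}$. Delete points from each $Z_\DD$ until $|Z_\DD|=(m-1)t+g+h$. Properties (a)--(c) are preserved.

We construct $\TT$ together with a $\DD$-coloring $\chi_\DD$ for every rich $\DD$. The first edge is a disjoint union
\[ E=K\cup B_1\cup\dots\cup B_m\cup R\cup W, \]
where $|K|=h$, $|B_j|=t$, $|R|=g+h$, and $W$ holds the remaining vertices. Let $U=B_1\cup\dots\cup B_m\cup R$. We identify each {\em block} $B_j$ with $[t]$, and so regard $\tau_j$ as a family of subsets of $B_j$. It contains $\emptyset$ and is closed under unions. By (a) and~\eqref{eq:dense},
\begin{equation}\label{eq:tau}
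\parbox{13.5cm}{\em each vertex of $B_j$ lies in a member of $\tau_j$ of size at most $h$, and each $h$-subset of $B_j$ contains a nonempty member of $\tau_j$.}
\end{equation}
If $\DD$ has type $\tau_j$, let $\chi_\DD$ map $K$ onto $K_\DD$, the block $B_j$ onto $B_\DD$ in increasing order, the set $U\setminus B_j$ onto $Z_\DD$, and $W$ onto the remaining colors. Thus a set $D\subseteq B_j$ is in $\tau_j$ if and only if $\chi_\DD(D)\in\DD$.

To {\em replace} a nonempty subset $X$ of an edge $F$ means to add the edge $(F\setminus X)\cup X'$, with parent $F$, where $X'$ is a set of $|X|$ new vertices. The replacement is {\em legal} if $\chi_\DD(X)\in\DD$ for every rich $\DD$. After a legal replacement we may extend $\chi_\DD$ by any bijection $X'\to\chi_\DD(X)$, chosen separately for each $\DD$. Where no bijection is specified below, it is arbitrary.

\medskip
{\bf Step 1.} Replace $U$ in $E$, and call the new edge $E'$. This is legal, since $\chi_\DD(U)=B_\DD\cup Z_\DD\in\DD$. Fix a set $B'$ of $t$ new vertices of $E'$, and extend the colorings so that $\chi_\DD(B')=B_\DD$ for every rich $\DD$. Then, for each $Y\subseteq E'$ with $|Y|\leq g$, replace the set $E'\setminus(K\cup B'\cup Y)$ in $E'$. This set is nonempty because $r\geq h+t+z$, and the replacement is legal by (c).

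\medskip
{\bf Step 2.} For every choice of $D_1\in\tau_1,\dots,D_m\in\tau_m$, replace the set
\[ X=R\cup D_1\cup\dots\cup D_m \]
in $E$, and call the new edge $E_X$. If $\DD$ has type $\tau_j$, then $\chi_\DD(X)$ is the union of $\chi_\DD(D_j)\in\DD$ and a subset of $Z_\DD$ with at least $h$ elements. So the replacement is legal by (b).

Among the new vertices $X'$ of $E_X$, fix a set $Q$ with $|Q|=\max_j|D_j|$. For every $j$ and every rich $\DD$ of type $\tau_j$, extend $\chi_\DD$ so that $\chi_\DD(D_j)\subseteq\chi_\DD(Q)$. Then $\chi_\DD(X'\setminus Q)\subseteq Z_\DD$ for {\em every} rich $\DD$. Finally, replace each $(h+1)$-subset of $X'\setminus Q$ in $E_X$. This is legal by (b).

\medskip
The result is an $r$-tree $\TT$ of radius two that has a $\DD$-coloring for every rich $\DD$.

\subsection{The upper bound}

Suppose that $\TT$ has no $\DD$-coloring. Then $\DD$ is not rich. So there are an $i$ and an injection $\pi:[k_i]\to[r]$ such that $\pi(P)\in\DD$ implies $P\in\PP_i$. In a $\DD$-code, the words with prescribed entries outside $\pi([k_i])$ therefore form a $\PP_i$-code. Hence
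\[ M(n,\DD)\leq n^{r-k_i}M(n,\PP_i)=n^r d(n,\PP_i). \]
The upper bound in~\eqref{eq:main} now follows from Lemma~\ref{reduce}.

\subsection{The lower bound}

Fix $i$, and write $\PP=\PP_i$ and $k=k_i$. Let $\CC\subseteq{\bf Z}_n^k$ be a largest $\PP$-code. Choose disjoint $N$-element sets $V_1,\dots,V_k\subseteq[r]$, and let
\[ \Hh=\Big\{x\in{\bf Z}_n^r:\ \Big(\sum_{a\in V_1}x_a,\ \dots,\ \sum_{a\in V_k}x_a\Big)\in\CC\Big\}. \]
This is an $r$-partite $r$-graph with $rn$ vertices and $n^{r-k}|\CC|=n^r d(n,\PP)$ edges. By~\eqref{eq:scale}, it suffices to show that $\Hh$ does not contain $\TT$.

Suppose that it does. Give a vertex of $\TT$ the {\em mark} $v\in[k]$ if its image is $(a,x_a)$ for some $a\in V_v$. Let $\mu(X)$ be the number of marked vertices in a set $X$. Each edge has exactly $N$ vertices with each mark, and so has $kN\leq g$ marked vertices.

Consider a set $X$ that was replaced in the construction. The words of the parent and the child differ exactly in the coordinates occupied by $X$. So their $v$-th sums are equal if the mark $v$ does not occur in $X$, and different if it occurs once. Since $\CC$ is a $\PP$-code,
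\begin{equation}\label{eq:marks}
\mbox{\em if no mark occurs twice in a replaced set, then its set of marks is in $\PP$.}
\end{equation}
In particular, by~\eqref{eq:nosingle},
\begin{equation}\label{eq:notone}
\mbox{\em no replaced set contains exactly one marked vertex.}
\end{equation}

\begin{claim}\label{c:W}
$\mu(W)=0$.
\end{claim}

\begin{proof}
Suppose that $e\in W$ is marked. Then $e\in E'\setminus(K\cup B')$. Let $Y$ be the set of the other marked vertices of $E'$. The set $E'\setminus(K\cup B'\cup Y)$ was replaced in Step 1, and $e$ is its only marked vertex. This contradicts~\eqref{eq:notone}.
\end{proof}

\begin{claim}\label{c:merge}
For all $D_1\in\tau_1,\dots,D_m\in\tau_m$,
\[ \mu(R)+\sum_{j=1}^m\mu(D_j)\leq\max_j|D_j|. \]
In particular, $\mu(R)=0$.
\end{claim}

\begin{proof}
Let $X$, $X'$ and $Q$ be as in Step 2. We have $|X'\setminus Q|\geq|R|=g+h$, so $X'\setminus Q$ has at least $h$ unmarked vertices. If it also had a marked vertex, then some $(h+1)$-subset of $X'\setminus Q$ would violate~\eqref{eq:notone}. Thus $\mu(X')\leq|Q|$. The edges $E$ and $E_X$ have equally many marked vertices, so $\mu(X)=\mu(X')$, and the inequality follows. For the last statement, take all $D_j$ empty.
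\end{proof}

\begin{claim}\label{c:one}
Some block contains a vertex with each of the $k$ marks.
\end{claim}

\begin{proof}
Since $\mu(W)=\mu(R)=0$ and $|K|=h$, each mark occurs at least $N-h>0$ times in $B_1\cup\dots\cup B_m$. Call a block {\em occupied} if it has a marked vertex. It is enough to show that only one block is occupied.

By~\eqref{eq:tau}, for each occupied block $B_j$ we can choose $D_j\in\tau_j$ with $|D_j|\leq h$ and $\mu(D_j)\geq 1$. Let $D_j=\emptyset$ for the other blocks. Claim~\ref{c:merge} shows that at most $h$ blocks are occupied. So one of them, say $B_1$, has at least $(N-h)/h=2h-1$ marked vertices.

Let $D^*$ be the union of all members of $\tau_1$ that consist of marked vertices. Then $D^*\in\tau_1$. By~\eqref{eq:tau}, fewer than $h$ marked vertices of $B_1$ lie outside $D^*$, so $\mu(D^*)=|D^*|\geq h$. Suppose that another block $B_j$ is occupied. Apply Claim~\ref{c:merge} to $D^*$ and $D_j$, with the empty set in all other blocks. We get
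\[ |D^*|+1\leq\max\{|D^*|,|D_j|\}=|D^*|, \]
which is impossible.
\end{proof}

By Claim~\ref{c:one}, some block $B_j$ has vertices $y_1,\dots,y_k$ such that $y_v$ has the mark $v$. Let $\DD$ be a rich structure of type $\tau_j$, and put $\pi(v)=\chi_\DD(y_v)$. As $\DD$ is rich, there is a set $P\notin\PP$ with $\pi(P)\in\DD$. Then $D=\{y_v: v\in P\}$ belongs to $\tau_j$, so $R\cup D$ was replaced in Step 2. This set has one vertex with each mark in $P$ and no other marked vertices. By~\eqref{eq:marks}, $P\in\PP$, a contradiction. Hence $\Hh$ does not contain $\TT$, and Theorem~\ref{th:main} is proved.

\section{Trees with Tur\'an number of order $n^{r-1}$ or $n^{r-2}$}\label{s:top}

We use entropy to bound the size of a code. Let $\DD$ be a difference structure on $[k]$, and let $e\notin I\subseteq[k]$. Say that $I$ {\em pins} $e$ if no $D\in\DD$ satisfies $e\in D\subseteq I\cup\{e\}$. If $I$ pins $e$, then so does every subset of $I$.

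Let $n\geq 2$, let $x$ be a uniformly random word of a nonempty $\DD$-code $\CC\subseteq[n]^k$, and let $H$ denote entropy to the base $n$. Put
\[ \rho(I)=|I|-H(x)+H(x_{[k]\setminus I}). \]
Then $\rho(\emptyset)=0$ and $|\CC|=n^{k-\rho([k])}$. The function $\rho$ is submodular because entropy is, and it is nondecreasing because each coordinate has entropy at most $1$. If $I$ pins $e$, then $x_e$ is determined by the coordinates outside $I\cup\{e\}$. So
\begin{equation}\label{eq:pin}
\rho(I\cup\{e\})=\rho(I)+1\quad\mbox{whenever $I$ pins $e$.}
\end{equation}

The following lemma restates, for difference structures, the characterization of broadcast rate two by Blasiak, Kleinberg and Lubetzky~\cite{BKL}. The auxiliary graph in the proof is the alignment graph of Maleki, Cadambe and Jafar~\cite{MCJ}.

\begin{lemma}\label{gap}
Let $\DD$ be a proper difference structure on $[r]$. Then $M(n,\DD)\leq n^{r-1}$. If $\DD$ contains no structure $\Ss(P)$, then $M(n,\DD)\leq n^{r-2}$. If it contains no structure $\Ss(P_1,\dots,P_c)$ with $c\geq1$, then $M(n,\DD)\leq n^{r-2-1/(r-1)}$.
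\end{lemma}

\begin{proof}
Let $P=\{e:\{e\}\notin\DD\}$, which is nonempty since $\DD$ is proper. The empty set pins each $e\in P$, so $\rho(\{e\})=1$ for $e\in P$. This gives the first bound. Since $\DD$ is closed under unions,
\begin{equation}\label{eq:witness}
\mbox{\em if $D\notin\DD$, then $(D\cap P)\setminus\{e\}$ pins $e$ for some $e\in D\cap P$.}
\end{equation}

Suppose that some $D\in\Ss(P)$ is not in $\DD$, and take $e$ as in~\eqref{eq:witness}. Since $|D\cap P|\neq 1$, there is a point $u\in P$ such that $\{u\}$ pins $e$. Then $\rho([r])\geq\rho(\{u,e\})=2$, which is the second bound.

For the third bound, write $\rho([r])=2+\eta$; we know that $\eta\geq 0$. Define a graph on $P$ by joining $u$ and $v$ when $\{u,v\}$ pins some point. By~\eqref{eq:pin}, every edge $uv$ has $\rho(\{u,v\})\leq 1+\eta$. For a path $v_0\dots v_s$ in this graph, submodularity gives
\[ \rho(\{v_0,\dots,v_s\})\leq\rho(\{v_0,\dots,v_{s-1}\})+\rho(\{v_{s-1},v_s\})-\rho(\{v_{s-1}\}), \]
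so $\rho(\{v_0,\dots,v_s\})\leq 1+s\eta$ by induction.

Let $P_1,\dots,P_c$ be the components of the graph. By assumption, some $D\in\Ss(P_1,\dots,P_c)$ is not in $\DD$. Take $e$ as in~\eqref{eq:witness}, and let $I=(D\cap P)\setminus\{e\}$. Any two points of $I$ are adjacent, so $D$ meets at most two components. By the definition of $\Ss(P_1,\dots,P_c)$, the component of $e$ then contains a point $u\in I$. Since $\{u\}$ pins $e$, a path from $u$ to $e$ gives $2=\rho(\{u,e\})\leq 1+(r-1)\eta$. Hence $\eta\geq 1/(r-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:top}]
Let $p\geq r$ be a prime. Given $P_1,\dots,P_c$, consider the words $x\in{\bf Z}_p^r$ with
\[ \sum_{j=1}^c\Big(\sum_{a\in P_j}x_a\Big)\,(1,j)=(0,0)\quad\mbox{in } {\bf Z}_p^2. \]
There are at least $p^{r-2}$ such words, and $p^{r-1}$ if $c=1$. Any two of the vectors $(1,j)$ are linearly independent. So if the set on which two of these words differ meets at most two of the $P_j$, then it meets none of them in exactly one point. Thus the words form an $\Ss(P_1,\dots,P_c)$-code. The lower bounds in (i) and (ii) follow from Lemma~\ref{reduce} and Bertrand's postulate.

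If $\TT$ has no $\DD$-coloring, then it has no $\DD'$-coloring for any difference structure $\DD'\subseteq\DD$. So in case (ii) such a $\DD$ contains no $\Ss(P)$, and in case (iii) it contains no $\Ss(P_1,\dots,P_c)$. The three upper bounds now follow from Lemmas~\ref{reduce} and~\ref{gap}.
\end{proof}

\section{Exponents: Proofs of Theorems~\ref{th:rat} and~\ref{th:undec}}\label{s:rat}

Let $p$ and $q$ be positive integers with $p\geq 2q$. Let $\PP_{p,q}$ consist of the sets $D\subseteq{\bf Z}_p$ in which every element is at cyclic distance less than $q$ from some other element of $D$. This is a proper difference structure. The next lemma is a form of the theorem of Blasiak, Kleinberg and Lubetzky on circulant graphs~\cite[Theorem 5.3]{BKL}. We include a proof, since we need the bound up to a constant factor.

\begin{lemma}\label{circ}
$d(n,\PP_{p,q})=\Theta(n^{-p/q})$.
\end{lemma}

\begin{proof}
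An {\em arc} is a set of cyclically consecutive points of ${\bf Z}_p$. By~\eqref{eq:scale}, for the lower bound we may assume that $n=u^q$. Let the entry in position $i$ consist of $q$ elements of ${\bf Z}_u$, one for each arc of size $q$ through $i$. Take all words in which, for each of the $p$ arcs of size $q$, the elements belonging to that arc sum to zero. There are $u^{p(q-1)}=n^{p-p/q}$ such words. If two of them differ in position $i$, then they also differ in another position of some arc of size $q$ through $i$. So they form a $\PP_{p,q}$-code.

For the upper bound, take any nonempty $\PP_{p,q}$-code and the function $\rho$ of Section~\ref{s:top}. For $0\leq j\leq p$, let $f(j)$ be the average of $\rho$ over the $p$ rotations of $\{1,\dots,j\}$. Then $f$ is nondecreasing and $f(1)=1$. Submodularity, applied to an arc and its shift by one, shows that $f$ is concave.

Put $s=p-2q+1$. The point $s+q$ is at distance at least $q$ from every point of $\{1,\dots,s\}$, so this arc pins it. The same holds for all rotations, and~\eqref{eq:pin} gives $f(s+q)\geq f(s)+1$. By concavity, $f(j+1)-f(j)\geq 1/q$ for all $j<s$. Therefore
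\[ \rho({\bf Z}_p)\geq f(s)+1\geq 2+\frac{s-1}{q}=\frac pq, \]
and the code has at most $n^{p-p/q}$ words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rat}]
By Theorem~\ref{th:top}, only $\alpha=1$ and $\alpha\geq 2$ are possible. Two disjoint edges give $\alpha=1$. For $\alpha=p/q\geq 2$, apply Theorem~\ref{th:main} to the single structure $\PP_{p,q}$ and use Lemma~\ref{circ}.
\end{proof}

A function $\phi:2^{[k]}\to{\bf R}$ is {\em almost entropic} if it is a pointwise limit of functions $A\mapsto H(\xi_A)$, where $(\xi_1,\dots,\xi_k)$ is a finitely supported random vector and entropy is now taken to the base $2$. A matroid is almost entropic if its rank function is. We use two known results.

\begin{theorem}[Yashfe~\cite{Yashfe}]\label{th:Y}
No algorithm decides whether a given finite matroid is almost entropic.
\end{theorem}

\begin{theorem}[Kupavskii and Terekhov~\cite{KT}]\label{th:KT}
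Let $\DD$ be a difference structure on $[k]$, and let ${\rm cl}(A)$ be the smallest superset of $A$ whose complement is in $\DD$. Then $\lim_{n\to\infty}\log_n M(n,\DD)$ is the maximum of $\phi([k])$ over all almost entropic $\phi$ such that $\phi(A)\leq|A|$ and $\phi(A)=\phi({\rm cl}(A))$ for all $A\subseteq[k]$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:undec}]
Take a matroid on $[k]$ with rank function ${\rm rk}$. If ${\rm rk}([k])=k$, then it is almost entropic. Otherwise the complements of its flats form a proper difference structure $\PP$, and ${\rm cl}$ is the closure operator of the matroid.

Let $\phi$ be as in Theorem~\ref{th:KT}. If $I$ is a basis of a set $A$, then $\phi(A)=\phi(I)\leq|I|={\rm rk}(A)$. Suppose that $\phi([k])={\rm rk}([k])$, and extend $I$ to a basis $J$ of $[k]$. Entropy is subadditive, so $|J|=\phi(J)\leq\phi(I)+|J\setminus I|$. Hence $\phi(A)={\rm rk}(A)$ for every $A$. It follows that $M(n,\PP)=n^{{\rm rk}([k])+o(1)}$ only if the matroid is almost entropic. The converse holds as well, by taking $\phi={\rm rk}$.

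The construction in Subsection~\ref{ss:constr} is effective: a suitable $r$ can be computed from $k$, and all choices can be made by finite search. Applied to $\PP$, it gives an $r$-tree $\TT$ with $\ex_r(n,\TT)=\Theta(n^{r-k}M(n,\PP))$. So for $a=r-k+{\rm rk}([k])$, we have $\ex_r(n,\TT)=n^{a+o(1)}$ exactly when the matroid is almost entropic. Theorem~\ref{th:Y} completes the proof.
\end{proof}

\end{document}
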